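\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\scc}{\mathrm{sc}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
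\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\title[Singular continuous spectrum on the strip]{Singular continuous spectrum for open sets of quasi-periodic Jacobi block matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Diophantine frequency we find an open set of even real analytic potentials on the strip of width two for which the Schr\"odinger operator has singular continuous spectrum at almost every phase, and the integrated density of states has a singular part. Avila's spectral dichotomy therefore fails for even potentials on the strip. The open set contains the weakly coupled Harper operators made of one subcritical and one supercritical chain. For these we determine the weights of all three spectral types in the weak coupling limit: the entire overlap of the two spectra becomes singular continuous. The proof compares four inverses of the operator, obtained by complexifying both the phase and the dual phase.
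\end{abstract}

\maketitle

\section{Introduction}

We consider the simplest quasi-periodic Jacobi block matrices, namely the Schr\"odinger operators
\begin{equation}\label{eq:H}
(H_{V,\theta}\Phi)_n=\Phi_{n+1}+\Phi_{n-1}+V(\theta+n\omega)\Phi_n,\qquad \Phi\in\ell^2(\Z,\C^2).
\end{equation}
The frequency is fixed and Diophantine, $\omega\in\mathrm{DC}$: for some $a>0$ and $A>1$,
\[
\|k\omega\|_{\T}\ge a|k|^{-A}\quad\text{for all }k\ne0 .
\]
Fix $\delta>0$. Let $\cV$ be the real Banach space of bounded analytic $1$-periodic $2\times2$ matrix functions on $|\mathrm{Im}\,\theta|<\delta$ which are real symmetric on $\T$ and even, $V(-\theta)=V(\theta)$. We write $\Sigma_V$ for the spectrum, $L_1\ge L_2\ge0$ for the nonnegative Lyapunov exponents, and
\[
\mu_V(B)=\int_\T \tr\,\chi_B(H_{V,\theta})(0,0)\,d\theta
\]
for the density of states measure. It has total mass $2$, and its distribution function is the integrated density of states (IDS).

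Han and Schlag \cite{HS} proved that the IDS of a Jacobi block matrix is H\"older continuous near energies where the smallest nonnegative exponent is positive. Our concern is the part of the spectrum where this exponent vanishes. On the line, that part is described by Avila's global theory \cite{Global,ARC}. A typical analytic potential has no critical energies, and then both the spectrum and the IDS are purely absolutely continuous where the exponent vanishes. The singular continuous spectrum and the singular IDS of the critical almost Mathieu operator are exceptional. We show that on the strip they are stable.

\begin{theorem}\label{thm:main}
Let $\omega\in\mathrm{DC}$. There is a non-empty open set $\mathcal O\subset\cV$ such that for every $V\in\mathcal O$ the operator $H_{V,\theta}$ has singular continuous spectrum for a.e.\ $\theta$, and $\mu_V$ is not absolutely continuous. The set $\mathcal O$ contains the coupled Harper potentials
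\begin{equation}\label{eq:harper}
V(\theta)=\begin{pmatrix}2\lambda_1\cos2\pi\theta&g\\ g&2\lambda_2\cos2\pi\theta\end{pmatrix},\qquad 0\le\lambda_1<1<\lambda_2,\quad 0<|g|<g_0(\omega,\lambda_1,\lambda_2).
\end{equation}
\end{theorem}

This follows from a quantitative theorem about an arbitrary pair of even chains. Let $V^0=\diag(v_1,v_2)\in\cV$ and $\mu_0=\mu_{V^0}$. Let $H^{(i)}$ be the scalar operator with potential $v_i$. Denote by $\Sigma^{(i)}$, $L^{(i)}$, $\kappa^{(i)}$ its spectrum, Lyapunov exponent and acceleration, and by $\varrho_i$ the density of the absolutely continuous part of its density of states. The sets
\[
\cX=\{L^{(1)}=0\}\subset\Sigma^{(1)},\qquad \cY=\{L^{(2)}>0,\ \kappa^{(2)}=1,\ \varrho_2>0\}\subset\Sigma^{(2)}
\]
carry extended states of the first chain and localized states of the second. Put
\[
S_\ac=\cX\setminus\Sigma^{(2)},\qquad S_\pp=\cY\setminus\Sigma^{(1)},\qquad S_\scc=\cX\cap\cY,\qquad m_\bullet=\int_{S_\bullet}(\varrho_1+\varrho_2)\,dE .
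\]
For a scalar function $w$ let $W_w=\left(\begin{smallmatrix}0&w\\ w&0\end{smallmatrix}\right)$.

\begin{theorem}\label{thm:general}
Let $\omega\in\mathrm{DC}$ and $\epsilon>0$. There are an open ball $\mathcal U\subset\cV$ centered at $V^0$, a real even trigonometric polynomial $w\neq0$, and a relatively closed set $\mathcal E\subset\mathcal U$ with the following properties. The set $\mathcal E$ meets every line $V+\R W_w$ in finitely many points, and it meets $V^0+\R W_w$ at most in $V^0$. For every $V\in\mathcal U\setminus\mathcal E$ there are disjoint Borel sets $K_\ac,K_\pp,K_\scc\subset\Sigma_V$ with $\mu_V(K_\bullet)\ge m_\bullet-\epsilon$ such that:
\begin{enumerate}
\item[(a)] on $K_\ac$, the operator $H_{V,\theta}$ is purely absolutely continuous for every $\theta$;
\item[(b)] on $K_\pp$, it is pure point with exponentially decaying eigenfunctions for every $\theta$;
\item[(c)] $K_\scc$ has Lebesgue measure zero, $L_2=0$ on $K_\scc$, and $K_\scc$ contains no eigenvalue of $H_{V,\theta}$ unless $2\theta\in\Z+\omega\Z$.
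\end{enumerate}
If $v_i=2\lambda_i\cos2\pi\theta$ with $0\le\lambda_1<1<\lambda_2$, then one can take $w=1$, and
\begin{equation}\label{eq:masses}
m_\ac+m_\pp+m_\scc=2,\qquad m_\scc=\mu_0(\Sigma^{(1)}\cap\Sigma^{(2)})>0 .
\end{equation}
\end{theorem}

\begin{remark}
For \eqref{eq:harper}, the phase-averaged weights of the three spectral types thus converge to $m_\ac$, $m_\pp$, $m_\scc$ as $g\to0$, $g\neq0$. At $g=0$ the singular continuous weight is zero. If $\lambda_1=0$, all three limits are positive, because $\Sigma^{(2)}$ is nowhere dense \cite{Puig} and is not contained in $[-2,2]$.
\end{remark}

\begin{remark}\label{rem:scope}
Openness refers to $\cV$. The proof uses both reality and evenness, and we make no claim about potentials which are not even. Evenness alone does not produce the phenomenon. On the line, the critical pairs $(v,E)$ lie in countably many analytic hypersurfaces \cite{Global}. The functions defining them are invariant under $v(\theta)\mapsto v(-\theta)$, so their gradients at an even potential are even, and they still define hypersurfaces among even potentials. We also leave open whether the IDS in Theorem~\ref{thm:main} is H\"older continuous. Lemma~\ref{lem:modulus} gives a weaker modulus.
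\end{remark}

We recall the earlier work. H\"older continuity of the IDS at positive Lyapunov exponent goes back to Goldstein and Schlag \cite{GS1}. The exponent was tied to the acceleration in \cite{HS1,HS}, and Ye and You \cite{YY} showed that this relation is sharp. Absolute continuity of the IDS is known for the non-critical almost Mathieu operator \cite{AD}, for non-critical Type~I operators \cite{GJ}, and for large analytic potentials \cite{LWYZ}; see also \cite{GS2}. For Diophantine frequencies, singular continuous spectrum at almost every phase is known in exactly solvable families, notably the critical almost Mathieu and extended Harper operators \cite{AJM,J}. We know of no earlier open set of analytic potentials with this property.

The model \eqref{eq:harper} was studied in \cite{HS3}. It is shown there that localization and absolutely continuous spectrum both occur when $\lambda_2$ is large and $\lambda_1,g$ are small. Lin, Chen, Guo and Gong \cite{LCGG} predicted a critical phase in the overlap of the two spectra, on the basis of numerical simulations. Their explanation is that the localized chain acts on the extended one as an unbounded potential, which should exclude extended states as in \cite{SS}. Theorem~\ref{thm:general} proves the spectral part of this prediction in the weak coupling limit. We do not address multifractality.

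Here is the idea of the proof. Write $H_V$ in terms of the shift $U$ and the operator $Z$ of multiplication by $e^{2\pi i(\theta+n\omega)}$, and replace $(Z,U)$ by $(e^\xi Z,e^\eta U)$. The extended chain becomes invertible for $\eta\ne0$, and the localized chain for $\xi\neq0$. So the weakly coupled operator is invertible at the four corners of a small square in the $(\xi,\eta)$ plane. The alternating sum $\Xi$ of these four inverses vanishes for decoupled chains, and is nonzero to first order in the coupling. Along the top side of the square, a scalar KAM scheme expresses the inverse as a series of simple poles in $\theta$. The reality of $V$ keeps these poles on the real axis, and evenness does the same for the Aubry dual. If $\Xi\ne0$, some pole survives in the difference of the Green's functions for $\eta>0$ and $\eta<0$, which is then not integrable in $\theta$. Absolutely continuous spectrum would make this difference integrable, and an eigenvalue would do so for the dual.

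Several ingredients are borrowed. Excluding eigenvalues through the Wronskian of two square integrable dual solutions is the idea of Avila, Jitomirskaya and Marx \cite{AJM}. The rank computation in Lemma~\ref{lem:chains} is a version of the theorem that the dual center has dimension $2\kappa$ \cite{GJYZ,GJ}. Definition~\ref{def:red} is a Grushin problem \cite{SZ}, and the iteration is of Dinaburg--Sinai type \cite{DSi}. The proof of Lemma~\ref{lem:modulus} combines ideas from \cite{GS1,BJ,AJS}.

Section~\ref{sec:pre} collects the preliminaries. Section~\ref{sec:chains} treats the decoupled chains and Section~\ref{sec:kam} the coupled operator. The poles are analyzed in Section~\ref{sec:poles}, and the two theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:modulus} contains the proof of Lemma~\ref{lem:modulus}.

\section{Lyapunov exponents, weighted algebras, and Green's functions}\label{sec:pre}

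Let $\T_\xi$ be the circle $\mathrm{Im}\,\theta=-\xi/2\pi$, on which $|e^{2\pi i\theta}|=e^\xi$. We call $\rho\in\R$ \emph{non-resonant} if $2\rho\notin\Z+\omega\Z$. We call it \emph{$\omega$-Diophantine} if $\|2\rho-n\omega\|_\T\ge c(1+|n|)^{-\tau}$ for some $c,\tau>0$ and all $n\in\Z$.

\subsection{Lyapunov exponents and the density of states}
The transfer matrix
\[
M_E(\theta)=\begin{pmatrix}E-V(\theta)&-I\\ I&0\end{pmatrix}
\]
lies in $\mathrm{Sp}(4,\C)$, also for complex $\theta$ and $E$. Its exponents on $\T_\xi$ therefore have the form $L_1(\xi)\ge L_2(\xi)\ge-L_2(\xi)\ge-L_1(\xi)$. Let $L^j(\xi)$ be the sum of the top $j$ exponents, and let $\kappa^j(\xi)$ be its right derivative in $\xi$. We use the following known facts.

\begin{lemma}[\cite{AJS,HP}]\label{lem:AJS}
The function $L^j$ is continuous in $(V,E,\xi)$ and convex in $\xi$. If the $j$-th exponent at $\xi$ exceeds the next one, then $\kappa^j(\xi)\in\Z$. If $E\in\Sigma_V$ and $L_2(0)>0$, then $\kappa^2(0)\ge1$.
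\end{lemma}

\begin{lemma}[\cite{CS,KS}]\label{lem:KS}
At $\xi=0$, one has $L^2(z)=\int\log|z-E|\,d\mu_V(E)$ for all $z\in\C$. For a.e.\ $\theta$ and Lebesgue a.e.\ $E$ with $L_1>0=L_2$, the absolutely continuous spectrum has multiplicity two at $E$. That is, the matrix $\mathrm{Im}\,(H_{V,\theta}-E-i0)^{-1}$ has rank two.
\end{lemma}

The log-H\"older bound of \cite{CS} just fails to be summable over the resonances that we remove. We need the following improvement, which assumes nothing about the exponents.

\begin{lemma}\label{lem:modulus}
There is $c_0=c_0(\omega)>0$ such that $\mu_V(J)\le C(\log 1/|J|)^{-1-c_0}$ for all intervals $J$ with $|J|\le1/2$. The constant $C$ is uniform for $V$ in bounded subsets of $\cV$.
\end{lemma}

\subsection{Bloch waves}
A \emph{Bloch wave} is a family of sequences
\begin{equation}\label{eq:bloch}
u_j(\theta)=e^{2\pi ij\rho}\psi(\theta+j\omega),\qquad 0\ne\psi\in L^2(\T,\C^d).
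\end{equation}

\begin{lemma}\label{lem:indep}
If $\rho$ is non-resonant, then $u(\theta)$ and $\bar u(\theta)$ are linearly independent for a.e.\ $\theta$.
\end{lemma}
\begin{proof}
The sequence $u(\theta+\omega)$ is $e^{-2\pi i\rho}$ times the shift of $u(\theta)$. By ergodicity $u\ne0$ a.e., and if the claim fails then $\bar u=c(\theta)u$ a.e., with $|c|=1$. This gives $c(\theta+\omega)=e^{4\pi i\rho}c(\theta)$, so $2\rho\in\Z+\omega\Z$.
\end{proof}

\begin{lemma}\label{lem:scalar}
{\rm(a)} For Lebesgue a.e.\ $E\in\cX$, the equation $H^{(1)}_\theta u=Eu$ is solved by a Bloch wave with $\psi$ analytic and $\rho$ $\omega$-Diophantine.

{\rm(b)} For Lebesgue a.e.\ $E\in\cY$, there is an $\omega$-Diophantine $\rho$ such that $H^{(2)}_\rho$ has an exponentially decaying eigenfunction with eigenvalue $E$.
\end{lemma}
\begin{proof}
By \cite{AFK}, for a.e.\ $E\in\cX$ the cocycle is analytically conjugate to a cocycle of rotations. Since $\omega\in\mathrm{DC}$, it is then conjugate to a constant rotation. This gives a Bloch wave for which $\pm2\rho$ equals the IDS modulo $\Z+\omega\Z$. By \cite{DS}, $\varrho_1>0$ a.e.\ on $\cX$, so $\rho$ is $\omega$-Diophantine for a.e.\ $E\in\cX$.

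By \cite{HS1} (see also \cite[Theorem 1.2]{HS3}), $H^{(2)}_\rho$ is Anderson localized on $\{L^{(2)}>0,\ \kappa^{(2)}=1\}$ for every $\omega$-Diophantine $\rho$. Such $\rho$ have full measure. So the energies in $\cY$ at which (b) fails are null for the density of states of $H^{(2)}$. They are Lebesgue null because $\varrho_2>0$ on $\cY$.
\end{proof}

\subsection{Weighted algebras and duality}
Let $q=e^{2\pi i\omega}$. We work with formal series
\[
X=\sum_{m,n}X_{m,n}Z^mU^n=\sum_nX_{[n]}U^n,\qquad UZ=qZU,
\]
and regard $X_{[n]}$ as a function of $\theta$ by setting $Z=e^{2\pi i\theta}$. For a compact rectangle $\Omega\subset\R^2$, possibly a point, let $\cA(\Omega)$ be the Banach algebra with norm
\[
\|X\|_\Omega=\sum_{m,n}|X_{m,n}|\max_{(\xi,\eta)\in\Omega}e^{m\xi+n\eta}.
\]
We use the same symbol for matrices and columns with entries in $\cA(\Omega)$. The inverses of one element in two such algebras are in general different series.

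For $(\xi,\eta)\in\Omega$ and $\theta\in\T_\xi$, define the infinite matrix
\begin{equation}\label{eq:kernel}
X_\theta(j,k)=X_{[k-j]}(\theta+j\omega),\qquad\text{so that}\quad |X_\theta(j,k)|\le\|X\|_\Omega\, e^{-\eta(k-j)} .
\end{equation}
It acts boundedly on sequences which are $O(e^{\eta j})$, and $X\mapsto X_\theta$ is multiplicative. The operator \eqref{eq:H} comes from $H_V=U+U^{-1}+V$.

The following maps respect the relation $UZ=qZU$:
\[
\begin{array}{llll}
X\mapsto\bar X: & Z\mapsto Z^{-1}, & U\mapsto U, & \text{antilinear, preserves products;}\\
X\mapsto X^T: & Z\mapsto Z, & U\mapsto U^{-1}, & \text{linear, reverses products;}\\
X\mapsto X^\#: & Z\mapsto Z^{-1}, & U\mapsto U, & \text{linear, reverses products;}\\
X\mapsto\cF X=\hat X: & Z\mapsto U, & U\mapsto Z^{-1}, & \text{linear, preserves products.}
\end{array}
\]
The maps $T$ and $\#$ also transpose matrices and columns. The first two maps correspond to conjugating and transposing $X_\theta$ for real $\theta$. The last one is Aubry duality. It maps $\cA(\Omega)$ isometrically onto $\cA(\Omega')$, where $\Omega'$ is the image of $\Omega$ under $(\xi,\eta)\mapsto(-\eta,\xi)$.

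We call $X$ \emph{real} if $\bar X=X$, \emph{even} if $X^T=X^\#$, and \emph{symmetric} if it is real, even and equal to $X^T$. Duality exchanges $T$ with $\#$ and commutes with the adjoint $X\mapsto\bar X^T$. Hence it preserves the class of real even elements and the class of symmetric elements. Also $\cF^2X=X$ for even $X$. For $V\in\cV$ and real $E$, both $H_V-E$ and $\hat H_V-E=Z+Z^{-1}+V(U)-E$ are symmetric. Taking Fourier series shows, for blocks of any size, that
\begin{equation}\label{eq:aubry}
H_{V,\rho}\phi=E\phi,\ \ 0\ne\phi\in\ell^2\quad\Longrightarrow\quad \text{\eqref{eq:bloch} with }\psi=\sum\phi_ne^{2\pi in\theta}\text{ solves }(\hat H_V-E)_\theta u=0\text{ a.e.}
\end{equation}

For a small $h>0$, with $3h<2\pi\delta$, we use the rectangles
\[
\square=[-3h,3h]^2,\qquad \Omega^0_r=[-3h,3h]\times[-r,r],\qquad \Omega^\up_r=[-3h,3h]\times[2h-r,2h+r].
\]
If $Q$ has an inverse $G_{\varsigma\varsigma'}$ at each of the four corners $(2h\varsigma,2h\varsigma')$, $\varsigma,\varsigma'=\pm$, we define the formal series
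\begin{equation}\label{eq:Xi}
\Xi(Q)=G_{++}-G_{+-}-G_{-+}+G_{--}.
\end{equation}
Note that $\Xi(\hat Q)=-\cF\,\Xi(Q)$.

Our two model elements are $a_y=U+U^{-1}-y$ and $b_y=\hat a_y=2\cos2\pi\theta-y$. Let $y=2\cos2\pi\rho\in(-2,2)$, $\alpha=e^{2\pi i\rho}$ and $e_j=\alpha^j$. Then $a_y$ has an inverse $a_y^\up$ for $\eta>0$ and an inverse $a_y^\dn$ for $\eta<0$. With $(u\otimes v)(j,k)=u_jv_k^T$, their matrices satisfy
\begin{equation}\label{eq:free}
a_y^\up-a_y^\dn=(e\otimes\bar e-\bar e\otimes e)/(\alpha-\bar\alpha).
\end{equation}

\subsection{Green's functions and Wronskians}
Let $Q\in\cA(\square)$ be symmetric and let $\theta$ be real. Let $\chi$ be the indicator function of $\{j\ge0\}$, and $J=Q_\theta\chi-\chi Q_\theta$. Then $J^T=-J$ and $|J(j,k)|\le Ce^{-3h(|j|+|k|)}$. A solution of $Q_\theta u=0$ is \emph{tempered} if $u_j=O(e^{h|j|})$. The Wronskian of two tempered solutions is $\langle v,Ju\rangle$, where $\langle v,u\rangle=\sum v_j^Tu_j$. It does not change when the cut in $\chi$ is moved, since $\langle v,[Q_\theta,\chi']u\rangle=0$ for finitely supported $\chi'$.

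Let $\mathcal S_\pm$ be the space of sequences which are $O(e^{\pm\eta j})$ for every $\eta\in(3h/2,5h/2)$. By a \emph{Green's function} we mean a matrix $G^\up$ such that $G^\up$ and $G^\dn=(G^\up)^T$ act by absolutely convergent sums on $\mathcal S_+$ and $\mathcal S_-$ respectively, and are left inverses of $Q_\theta$ there. We set $R=G^\up-G^\dn$.

\begin{lemma}\label{lem:wronskian}
Every tempered solution satisfies $u=RJu$. If $\rank R\le2$ and $u,v$ are linearly independent tempered solutions, then $\langle v,Ju\rangle\ne0$ and
\[
R=(u\otimes v-v\otimes u)/\langle v,Ju\rangle .
\]
\end{lemma}
\begin{proof}
We have $Ju=Q_\theta\chi u=-Q_\theta(1-\chi)u$, with $\chi u\in\mathcal S_+$ and $(1-\chi)u\in\mathcal S_-$. Hence $\chi u=G^\up Ju$ and $(1-\chi)u=-G^\dn Ju$. Under the additional hypotheses, $u$ and $v$ span the column space of the antisymmetric matrix $R$. So $R=c(u\otimes v-v\otimes u)$, and $u=RJu$ gives $c\langle v,Ju\rangle=1$.
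\end{proof}

\subsection{Series of simple poles}
Let $y=2\cos2\pi t$ with $t$ non-resonant. By a \emph{pole series} we mean a sum
\begin{equation}\label{eq:poles}
F(\theta)=f(\theta)+\sum_{l\in\Z}\frac{f_l(\theta)}{b_y(\theta+l\omega)},
\end{equation}
where $f,f_l$ are periodic, bounded and holomorphic for $|\xi|<3h$, and $\sup|f_l|\le Ce^{-h|l|}$. The poles $\pm t-l\omega$ are simple and distinct. The residues of $F$ are by definition those of the individual terms. The series is holomorphic for $0<|\xi|<3h$. It also converges on the set of full measure
\[
\Theta=\{\theta\in\T:\ \inf_l\,(1+l^2)\,|b_y(\theta+l\omega)|>0\}.
\]
Since $|b_y(\theta)|\ge|b_y(\mathrm{Re}\,\theta)|$, its values on $\Theta$ are vertical limits of its values off the real axis.

\begin{lemma}\label{lem:poles}
{\rm(a)} The Laurent coefficients of $F$ on $\T_{2h}$ and $\T_{-2h}$ agree if and only if all residues vanish.

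{\rm(b)} If $F\in L^1(\T)$, then all residues vanish.
\end{lemma}
\begin{proof}
Apply the residue theorem to each term. Up to a constant factor, the differences of the Laurent coefficients are the Fourier coefficients of the finite measure $\sum_p\mathrm{res}_p(F)\,\delta_p$. This proves (a).

For (b), suppose that some residue $r$ is nonzero. Let $F_N$ be the partial sum over $|l|\le N$, with $N$ so large that it contains this pole. Then $\mes\{|F_N|>2\lambda\}\ge|r|/(2\lambda)$ for large $\lambda$. The zeros of $b_y$ are simple, so the $l$-th term exceeds $c\lambda e^{-h|l|/2}$ on a set of measure at most $Ce^{-h|l|/2}/\lambda$. Hence $\mes\{|F-F_N|>\lambda\}\le Ce^{-hN/2}/\lambda$. Taking $N$ large gives $\liminf_{\lambda\to\infty}\lambda\mes\{|F|>\lambda\}>0$, so $F\notin L^1$.
\end{proof}

\section{Reduction of the decoupled chains}\label{sec:chains}

\begin{definition}\label{def:red}
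Let $\Omega$ be invariant under $\xi\mapsto-\xi$. Let $Q=\bar Q=Q^\#$ be a square matrix over $\cA(\Omega)$, and let $D=\bar D=D^\#\in\cA(\Omega)$ be scalar. We say that $Q$ \emph{reduces to $D$ on $\Omega$} if there are a real matrix $\Gamma=\Gamma^\#$ and real columns $\Psi,Y$ over $\cA(\Omega)$ with
\begin{equation}\label{eq:red}
Q\Psi=YD,\qquad Q\Gamma+Y\Psi^\#=1 .
\end{equation}
\end{definition}

Applying $\#$ gives
\begin{equation}\label{eq:red2}
\Psi^\#Q=DY^\#,\qquad \Gamma Q+\Psi Y^\#=1 .
\end{equation}
Thus $Q^{-1}=\Gamma+\Psi D^{-1}\Psi^\#$ at every point of $\Omega$ at which $D$ is invertible.

\begin{lemma}\label{lem:onechain}
Let $Q\in\cA(\square)$ be scalar and symmetric. Assume that
\begin{enumerate}
\item[(i)] $Q$ has an inverse $G^\up\in\cA(\Omega_h^\up)$, and $\rank R_\theta\le2$ for all real $\theta$;
\item[(ii)] $Q_\theta u=0$ is solved by a Bloch wave with $\rho$ non-resonant and $\psi\in\cA(\square)$.
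\end{enumerate}
Then $\hat Q$ reduces on $\square$ to $\sigma b_{y_0}$, where $\sigma=\pm1$ and $y_0=2\cos2\pi\rho$. The column $\Psi$ of this reduction is even and satisfies
\begin{equation}\label{eq:pos}
(\Psi^\#\Psi)_{[0]}(\rho)=\|\Psi_\rho\delta_0\|^2>0 .
\end{equation}
\end{lemma}
\begin{proof}
As $Q$ is real and even, $\overline{\psi(-\theta)}$ gives a Bloch solution with the same $\rho$. So we may assume that the Fourier coefficients $\psi_m$ are real. The Wronskian $\langle\bar u,Ju\rangle$ is purely imaginary, continuous and invariant under $\theta\mapsto\theta+\omega$. It is therefore constant, and it is nonzero by Lemmas~\ref{lem:indep} and~\ref{lem:wronskian}. Scale $\psi$ by a real number so that it equals $\sigma(\alpha-\bar\alpha)$. Put
\[
p=\frac12+\frac{U-U^{-1}}{2(\alpha-\bar\alpha)},\qquad \Psi=\psi p+\bar\psi(1-p).
\]
Since $\bar p=1-p$, the element $\Psi$ is real and even. Since $pe=e$ and $p\bar e=0$, we have $\Psi_\theta e=u$ and $\Psi_\theta\bar e=\bar u$. Write $a=a_{y_0}$. Lemma~\ref{lem:wronskian} and \eqref{eq:free} give
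\[
G^\up-G^\dn=\sigma\Psi(a^\up-a^\dn)\Psi^T,\qquad Q\Psi(a^\up-a^\dn)=0 .
\]
We can therefore define
\[
\Gamma=G^\up-\sigma\Psi a^\up\Psi^T=G^\dn-\sigma\Psi a^\dn\Psi^T,\qquad Y=\sigma Q\Psi a^\up=\sigma Q\Psi a^\dn .
\]
These series converge on $\Omega_h^\up$ and on its reflection in the $\xi$-axis, hence on $\square$. They are real and even, and $\Gamma=\Gamma^T$, because reversing the sign of $\eta$ exchanges the two expressions. By construction $Q\Psi=Y\sigma a$ and $Q\Gamma+Y\Psi^T=1$. Applying $\cF$ yields the reduction, with column $\hat\Psi$. Finally $\hat\Psi^\#$ is the adjoint of $\hat\Psi$, and $\hat\Psi_\rho\delta_0=(\psi_j)_{j\in\Z}\ne0$.
\end{proof}

Call $E_0\in S_\ac\cup S_\pp\cup S_\scc$ \emph{admissible} if it avoids the null sets of Lemma~\ref{lem:scalar}. From now on $h$ is chosen small depending on $E_0$.

\begin{lemma}\label{lem:chains}
Let $E_0$ be admissible.
\begin{enumerate}
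\item[(a)] If $E_0\in\cX$, then $H^{(1)}-E_0$ satisfies the hypotheses of Lemma~\ref{lem:onechain}, and $L^{(1)}(\xi)=0$ for $|\xi|\le3h$.
\item[(b)] If $E_0\in\cY$, then $\hat H^{(2)}-E_0$ satisfies them, and $L^{(2)}(\xi)=L^{(2)}(0)+|\xi|$ for $|\xi|\le3h$.
\item[(c)] If $E_0\notin\Sigma^{(i)}$, then $H^{(i)}-E_0$ is invertible in $\cA(\square)$.
\end{enumerate}
In {\rm(a)} and {\rm(b)}, $\rho$ is $\omega$-Diophantine.
\end{lemma}
\begin{proof}
(a) The Bloch waves $u,\bar u$ of Lemma~\ref{lem:scalar} extend to bounded solutions for $\theta$ in a complex strip. Their Wronskian is a constant, which is nonzero by Lemma~\ref{lem:indep}. So the transfer matrices are bounded there. Define $G^\up(j,k)$ to be $(u_j\bar u_k-\bar u_ju_k)/\langle\bar u,Ju\rangle$ for $j>k$, and zero otherwise. This is the required inverse, and $R$ has rank two.

(b) Hypothesis (ii) follows from Lemma~\ref{lem:scalar} and \eqref{eq:aubry}. Since $\kappa^{(2)}=1$, we have $L^{(2)}(\xi)=L^{(2)}(0)+|\xi|$ for small $|\xi|$. By \cite{Global}, the cocycle is uniformly hyperbolic on $\T_\xi$ for small $\xi\ne0$. Its Green's function is analytic in $\theta$ there, and it is $O(e^{-L^{(2)}(0)|j-k|/2})$ locally uniformly in $\xi$. Hence $H^{(2)}-E_0$ has an inverse $G^\to$ on $[h,3h]\times[-3h,3h]$ and an inverse $G^\gets$ on $[-3h,-h]\times[-3h,3h]$. Their duals are the inverses $G^\up$ and $G^\dn$ of $Q=\hat H^{(2)}-E_0$.

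It remains to compute the rank. By \eqref{eq:kernel}, $|R(j,k)|\le Ce^{h|j-k|}$. So the columns of $R$ are tempered solutions, and $RJR=R$ by Lemma~\ref{lem:wronskian}. On the Hilbert space with norm $\|e^{-2h|j|}\phi_j\|_{\ell^2}$, the operator $RJ$ is a product of two Hilbert--Schmidt operators, and it is idempotent. Thus $\rank R=\tr RJ$. This integer is continuous in $\theta$, hence constant. Now $J(k,j)=Q_\theta(k,j)(\chi(j)-\chi(k))$ and $\sum_k(\chi(k+n)-\chi(k))=n$. Averaging over $\theta$ and undoing the duality, we find
\[
\rank R=\sum_n n\int_\T Q_{[n]}(\theta)R_\theta(n,0)\,d\theta=\Big(\int_{\T_{2h}}-\int_{\T_{-2h}}\Big)\,\partial_\xi v_2(\theta)\,(H^{(2)}_\theta-E_0)^{-1}(0,0)\,d\theta .
\]
By the first order perturbation formula for uniformly hyperbolic cocycles, the real part of the integral over $\T_\xi$ is $\partial_\xi L^{(2)}(\xi)$. The rank is therefore $1-(-1)=2$.

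(c) The resolvent is analytic in $\theta$ near $\T$, and it decays exponentially by the Combes--Thomas estimate.
\end{proof}

If one diagonal entry of a diagonal $2\times2$ matrix reduces to $D$ and the other is invertible, then the matrix reduces to $D$: put the inverse into $\Gamma$, and extend $\Psi,Y$ by zero. This gives the following.

\begin{corollary}\label{cor:start}
Let $E_0$ be admissible and $Q_0=H_{V^0}-E_0$. If $E_0\in S_\pp$, then $Q_0$ reduces on $\Omega_h^0$. If $E_0\in S_\ac$, then $\hat Q_0$ reduces on $\Omega^0_h$. If $E_0\in S_\scc$, then both $Q_0$ and $\hat Q_0$ reduce on $\Omega_h^\up$. Each reduction is to some $\pm b_{y_0}$, with $y_0=2\cos2\pi\rho$ and $\rho$ $\omega$-Diophantine, and it satisfies \eqref{eq:pos}.
\end{corollary}

Let $E_0\in S_\scc$ be admissible. Then $Q_0$ is invertible at the four corners. So $\Xi(H_V-E)$ is defined for $(E,V)$ near $(E_0,V^0)$, and its coefficients are analytic in $(E,V)$. The inverse of each chain depends on only one of the two signs in \eqref{eq:Xi}, whence $\Xi(Q_0)=0$. The next lemma plays the role of the Fermi golden rule.

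\begin{lemma}\label{lem:golden}
There is a real even trigonometric polynomial $w$ with $\partial_g\Xi(Q_0+gW_w)|_{g=0}\ne0$. If $v_i=2\lambda_i\cos2\pi\theta$ and $0\le\lambda_1<1<\lambda_2$, then this holds for $w=1$.
\end{lemma}
\begin{proof}
Let $G^\up,G^\dn$ be the inverses of $H^{(1)}-E_0$, with difference $R$. Let $G^\to,G^\gets$ be those of $H^{(2)}-E_0$. The $(1,2)$ entry of the derivative is
\begin{equation}\label{eq:golden}
-\big(G^\up wG^\to-G^\dn wG^\to-G^\up wG^\gets+G^\dn wG^\gets\big).
\end{equation}
By Lemma~\ref{lem:onechain}, $H^{(2)}-E_0$ reduces on $\square$ to $\sigma b_{y_0}$, where $y_0=2\cos2\pi\rho$. Hence $G^\to$ and $G^\gets$ are the restrictions of $\Gamma+\sigma\Psi b_{y_0}^{-1}\Psi^T$ to $\xi>0$ and $\xi<0$. The matrix $R_\theta$ has bounded entries for $|\xi|\le 3h$. So the entries of $R_\theta w_\theta(\Gamma+\sigma\Psi b_{y_0}^{-1}\Psi^T)_\theta$ are pole series. Their residues at $\rho$ form a nonzero multiple of $(R_\rho w_\rho\phi)\otimes\phi$, where $\phi=\Psi_\rho\delta_0\ne0$. By Lemma~\ref{lem:poles}(a), it suffices to arrange that $R_\rho w_\rho\phi\neq0$. Pick $n_0$ with $\phi_{n_0}\ne0$, and take
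\[
w(\theta)=\big(1-\tfrac14(\cos2\pi\theta-\cos2\pi(\rho+n_0\omega))^2\big)^N .
\]
The numbers $\cos2\pi(\rho+n\omega)$ are distinct. So $R_\rho w_\rho\phi\to\phi_{n_0}R_\rho(\cdot,n_0)$ as $N\to\infty$. This limit is nonzero, since $R_\rho(n_0+1,n_0)=1$.

In the Harper case both $H^{(1)}$ and $\hat H^{(2)}$ have range one, and the inverses are the one-sided series of Lemma~\ref{lem:chains}(a). They contain only monomials $Z^mU^n$ with
\[
G^\up:\ n\le-1-|m|,\quad G^\dn:\ n\ge1+|m|,\quad G^\to:\ m\le-1-|n|,\quad G^\gets:\ m\ge1+|n| .
\]
For $w=1$, the four products in \eqref{eq:golden} are thus supported in $m+n\le-2$, $m-n\le-2$, $m-n\ge2$ and $m+n\ge2$ respectively. Only the first contains $(m,n)=(-1,-1)$, and only the terms of total degree $-1$ in each factor contribute to it. These terms are
\[
\sum_{j\ge0}(-\lambda_1U^{-1}Z)^jU^{-1}\qquad\text{and}\qquad \lambda_2^{-1}\sum_{k\ge0}(-\lambda_2^{-1}Z^{-1}U)^kZ^{-1}.
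\]
We need $j=k$, and $(U^{-1}Z)^jU^{-1}(Z^{-1}U)^j=q^jU^{-1}$. The contribution is $(\lambda_2-q\lambda_1)^{-1}U^{-1}Z^{-1}\ne0$.
\end{proof}

\section{Reduction of the coupled operator}\label{sec:kam}

\begin{lemma}\label{lem:stable}
Suppose that $Q$ reduces to $D$ on $\Omega$.

{\rm(a)} If $W=\bar W=W^\#$ and $\|\Gamma W\|_\Omega<1$, then $Q+W$ reduces to $D'=D+\Psi^\#W(1+\Gamma W)^{-1}\Psi$.

{\rm(b)} If $X\in\cA(\Omega)$ is scalar, real and invertible, then $Q$ reduces to $X^\#DX$.
\end{lemma}
\begin{proof}
For (a), keep $Y$ and set $\Psi'=(1+\Gamma W)^{-1}\Psi$ and $\Gamma'=\Gamma(1+W\Gamma)^{-1}$. From $\Psi'=\Psi-\Gamma W\Psi'$ we get
\[
(Q+W)\Psi'=YD+(1-Q\Gamma)W\Psi'=YD' .
\]
Moreover $(Q+W)\Gamma'+Y\Psi'^\#=(Q\Gamma+W\Gamma+Y\Psi^\#)(1+W\Gamma)^{-1}=1$. The symmetries are preserved. For (b), replace $\Psi,Y$ by $\Psi X$ and $Y(X^\#)^{-1}$.
\end{proof}

Fix $s\in(0,1)$ with $s(1+c_0)>1$, where $c_0$ is from Lemma~\ref{lem:modulus}. For $\gamma\in(0,1)$ put
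\[
\gamma_n=\gamma e^{-n^s},\qquad \mathcal N=\{y\in(-2,2):\ |y\pm2\cos\pi n\omega|\ge2\gamma_n\ \text{ for all }n\ge1\}.
\]
If $2\cos2\pi t\in\mathcal N$, then $t$ is non-resonant. For a function $X$ on an interval $I$ with values in a Banach algebra, we use the submultiplicative norm $\tn X=\sup_I\|X\|+|I|\,\mathrm{Lip}_I(X)$. In the next lemma $\Omega_r$ is either $\Omega^0_r$ or $\Omega_r^\up$.

\begin{lemma}\label{lem:kam}
Let $y_0=2\cos2\pi t_0\in(-2,2)$. There are $\varepsilon_*,C>0$, depending only on $\omega,h,s,\gamma,y_0$, such that the following holds. Let $P:I\to\cA(\Omega_h)$ satisfy $P=\bar P=P^\#$ and $\tn P\le\varepsilon\le\varepsilon_*$. Then there is $y:I\to(-2,2)$ with
\[
\tn{y-y_0+P_{[0]}(t_0)}\le C\varepsilon^{3/2},
\]
and whenever $y(E)\in\mathcal N$ there is a real invertible $X\in\cA(\Omega_{h/2})$ with $X^\#(b_{y_0}+P(E))X=b_{y(E)}$.
\end{lemma}
\begin{proof}
We first solve the linearized equation at $b=b_y$, $y=2\cos2\pi t$. The condition $P=P^\#$ says that $P_{[n]}(-\theta-n\omega)=P_{[n]}(\theta)$. For $n\ne0$ let $c_n=\cos\pi n\omega$, $s_n=\sin\pi n\omega$ and $\varphi=2\pi\theta+\pi n\omega$. Then
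\[
b(\theta+n\omega)+b(\theta)=4c_n\cos\varphi-2y,\qquad b(\theta+n\omega)-b(\theta)=-4s_n\sin\varphi .
\]
It follows that
\begin{equation}\label{eq:bezout}
p_n^+(\theta)\,b(\theta)+p_n^-(\theta)\,b(\theta+n\omega)=1,\qquad p_n^\pm=\frac{2c_n\cos\varphi+y\pm2c_n^2s_n^{-1}\sin\varphi}{2(2c_n-y)(2c_n+y)} .
\end{equation}
Note that $p_n^+(-\theta-n\omega)=p_n^-(\theta)$. For $n=0$, the function $P_{[0]}$ is even, so $f=(P_{[0]}-P_{[0]}(t))/b$ is analytic. If $P_{[0]}=Z^m+Z^{-m}$, then
\[
f=\sum_{|k|<m}\frac{\sin2\pi(m-|k|)t}{\sin2\pi t}\,Z^k .
\]
These coefficients and their $y$-derivatives are $O((m-|k|)^3)$. Hence $f$ and $P_{[0]}(t)$ are bounded linear functions of $P_{[0]}$, with Lipschitz dependence on $y$. Given $N$, put
\[
F=-\tfrac12f-\sum_{0<|n|\le N}p_n^+P_{[n]}U^n .
\]
Then $F$ is real, and $F^\#$ is given by the same formula with $p_n^-$. By \eqref{eq:bezout},
\begin{equation}\label{eq:step}
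(1+F)^\#(b_y+P)(1+F)=b_{y'}+P',
\end{equation}
where
\begin{equation}\label{eq:new}
y'=y-P_{[0]}(t),\qquad P'=\sum_{|n|>N}P_{[n]}U^n+F^\#bF+F^\#P+PF+F^\#PF .
\end{equation}

In order to define everything on all of $I$, we replace each factor $1/x$, $x=2c_n\pm y$, in \eqref{eq:bezout} by $x/\max(x^2,\gamma_{|n|}^2)$, and we take \eqref{eq:new} as a definition. Then still $P'=\bar P'=P'^\#$, and \eqref{eq:step} holds when $|2c_n\pm y|\ge\gamma_n$ for $1\le n\le N$. Since $|s_n|\ge c\gamma_{|n|}$, we have $\tn F\le C\gamma_N^{-5}\tn P$ as long as $\tn{y-y_0}\le1$.

Now iterate, starting from $y_0$ and $P$, with
\[
\varepsilon_j=\varepsilon^{(3/2)^j},\quad r_0=h,\quad r_{j+1}=r_j-\frac h{4(j+1)^2},\quad N_j=\frac{4(j+1)^2}{h}\log\frac1{\varepsilon_j}.
\]
Then $r_j>h/2$. Since $s<1$, for small $\varepsilon$ we have $\gamma_{N_j}\ge\varepsilon_j^{1/50}$ for all $j$. Suppose that the $j$-th error is at most $\varepsilon_j$ on $\Omega_{r_j}$. Then $\tn{F_j}\le C\varepsilon_j^{9/10}$ and $\tn{y_{j+1}-y_j}\le C\varepsilon_j$. The next error is at most $\varepsilon_j^2+C\varepsilon_j^{9/5}\le\varepsilon_{j+1}$ on $\Omega_{r_{j+1}}$. So $y_j$ stays near $y_0$ and converges to a function $y$ obeying the stated bound. Also $|y-y_j|\le C\varepsilon_j\le\gamma_{N_j}$. If $y(E)\in\mathcal N$, then \eqref{eq:step} therefore holds at every step, and we take $X=(1+F_0)(1+F_1)\cdots$.
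\end{proof}

We say that $E_0$ is a Lebesgue point of $\mu_0$ if the total variation of $\mu_0-(\varrho_1+\varrho_2)(E_0)\,dE$ on $[E_0-\ell,E_0+\ell]$ is $o(\ell)$. Lebesgue a.e.\ energy has this property.

\begin{proposition}\label{prop:local}
Let $E_0$ be admissible and a Lebesgue point of $\mu_0$, and let $\epsilon'>0$. For all small $\ell$, with $I=[E_0-\ell,E_0+\ell]$, there is a ball centered at $V^0$ with the following property. For each $V$ in this ball there is a Borel set $\mathcal G\subset I$ with
\[
\mu_V(\mathcal G)\ge\mu_0(I)-\epsilon'\ell,
\]
such that for $E\in\mathcal G$ the reductions listed in Corollary~\ref{cor:start} exist for $H_V-E$ in place of $Q_0$. They hold on the corresponding rectangles $\Omega_{h/2}$, and each is to some $\pm b_y$ with $y=2\cos2\pi t$ and $t$ non-resonant.
\end{proposition}
\begin{proof}
Consider one of the reductions of Corollary~\ref{cor:start}, to $\sigma b_{y_0}$. We have
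\[
y_0^2-4\cos^2\pi n\omega=-4\sin\pi(2\rho-n\omega)\sin\pi(2\rho+n\omega).
\]
As $\rho$ is $\omega$-Diophantine, $|y_0\pm2\cos\pi n\omega|\ge\gamma'n^{-\tau}$ for some $\gamma',\tau>0$. Choose $\gamma$ so that $4\gamma_n\le\gamma'n^{-\tau}$ for all $n\ge1$.

Let $\|V-V^0\|\le\ell^2$. Apply Lemma~\ref{lem:stable}(a) with $W=V-V^0-(E-E_0)$, or with its dual. We obtain a reduction to $\sigma(b_{y_0}+P)$, where
\[
\tn{P+\sigma(E-E_0)\Psi^\#\Psi}\le C\ell^2 .
\]
Lemma~\ref{lem:kam} and \eqref{eq:pos} yield a function $y$ with $\tn{y-y_0-\sigma\beta(E-E_0)}\le C\ell^{3/2}$, where $\beta>0$ depends only on $E_0$. For small $\ell$ it follows that $|y(E)-y(E')|\ge\frac\beta2|E-E'|$ and $|y-y_0|\le C\ell$. Hence the set where $|y(E)\pm2\cos\pi n\omega|<2\gamma_n$ is an interval $J_n^\pm$ of length at most $Ce^{-n^s}$. It is empty unless $n\ge c\ell^{-1/\tau}$. Outside these intervals, Lemmas~\ref{lem:kam} and~\ref{lem:stable}(b) give the required reduction. Let $\mathcal G$ be the complement in $I$ of all the intervals, from both reductions if there are two.

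The total length of the intervals is $o(\ell)$, uniformly in $V$. Since $E_0$ is a Lebesgue point, their union has $\mu_0$-measure at most $\epsilon'\ell/3$ if $\ell$ is small. Fix such an $\ell$. By Lemma~\ref{lem:modulus}, we can choose $n_0$ independent of $V$ so that the intervals with $n>n_0$ have total $\mu_V$-measure at most
\[
C\sum_{n>n_0}n^{-s(1+c_0)}\le\epsilon'\ell/3 .
\]
The complement in $I$ of the intervals with $n\le n_0$ has at most $4n_0+1$ components. The IDS of $V$ converges uniformly to that of $V^0$ as $V\to V^0$, because the latter is continuous. So on a small ball, the $\mu_V$- and $\mu_0$-measures of this complement differ by at most $\epsilon'\ell/3$.
\end{proof}

\section{Analysis of the poles of the Green's function}\label{sec:poles}

Let $Q\in\cA(\square)$ be a symmetric $2\times2$ matrix. An \emph{integrable family of solutions} for $Q$ is a measurable family of real positive semidefinite matrices $S_\theta=(S_\theta(j,k))_{j,k\in\Z}$, with $2\times2$ blocks, such that $\int_\T\tr S_\theta(0,0)\,d\theta<\infty$ and, for a.e.\ $\theta\in\T$,
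\[
S_{\theta+\omega}(j,k)=S_\theta(j+1,k+1),\qquad Q_\theta S_\theta=0,\qquad \rank S_\theta\ge2 .
\]
The following proposition is the heart of the paper.

\begin{proposition}\label{prop:key}
Suppose that $Q$ and $\hat Q$ reduce on $\Omega^\up_{h/2}$ to $\pm b_y$ and $\pm b_x$, where $y=2\cos2\pi t$ and $x=2\cos2\pi t'$ with $t,t'$ non-resonant. Suppose also that $\Xi(Q)\ne0$. Then:
\begin{enumerate}
\item[(a)] for a.e.\ $\theta\in\T_{2h}$, the equation $Q_\theta u=0$ has a nonzero bounded solution;
\item[(b)] neither $Q$ nor $\hat Q$ has an integrable family of solutions.
\end{enumerate}
\end{proposition}
\begin{proof}
The hypotheses are invariant under $Q\mapsto\hat Q$, so it suffices to prove (b) for $Q$.

\emph{The right side of the square.} Apply $\cF^{-1}$ to the reduction of $\hat Q$. We obtain $\tilde\Gamma,\tilde\Psi,\tilde Y$ in the algebra of the rectangle $[3h/2,5h/2]\times[-3h,3h]$, with
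\[
Q\tilde\Psi=\pm\tilde Ya_x,\qquad G_{++}=\tilde\Gamma\pm\tilde\Psi a_x^\up\tilde\Psi^T,\qquad G_{+-}=\tilde\Gamma\pm\tilde\Psi a_x^\dn\tilde\Psi^T .
\]
By \eqref{eq:free}, for $\theta\in\T_{2h}$ the matrix $(G_{++}-G_{+-})_\theta$ has rank at most two. Its columns are combinations of the bounded solutions $\tilde\Psi_\theta e$ and $\tilde\Psi_\theta\bar e$. As $Q$ is real, $G_{-\pm}=\overline{G_{+\pm}}$. So $\Xi(Q)\ne0$ forces $G_{++}-G_{+-}\ne0$, and (a) follows by analyticity in $\theta$.

\emph{The top side of the square.} Let $\Gamma,\Psi,Y$ reduce $Q$ to $\sigma b_y$, and define
\[
G^\up_\theta(j,k)=\Gamma_\theta(j,k)+\sigma\sum_l\frac{\Psi_\theta(j,l)\,\Psi^\#_\theta(l,k)}{b_y(\theta+l\omega)},\qquad G^\dn_\theta=(G^\up_\theta)^T,\qquad R_\theta=G^\up_\theta-G^\dn_\theta .
\]
Use \eqref{eq:kernel} with $\eta=5h/2$ for one factor of the numerator and with $\eta=3h/2$ for the other, the choice depending on the sign of $l$. This bounds the numerator by $C_{j,k}e^{-h|l|}$. So every entry of $R_\theta$ is a pole series. On $\T_{\pm2h}$, the matrix $R_\theta$ is that of $G_{\pm+}-G_{\pm-}$. Since $\Xi(Q)\ne0$, Lemma~\ref{lem:poles} shows that
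\begin{equation}\label{eq:notL1}
\text{some entry of }R_\theta\text{ does not belong to }L^1(\T).
\end{equation}
The $3\times3$ minors of $R_\theta$ are holomorphic for $0<\xi<3h$, and they vanish on $\T_{2h}$ by the first step. They therefore vanish identically. Taking vertical limits, $\rank R_\theta\le2$ for $\theta\in\Theta$.

For $\theta\in\Theta$, division by $b_y(\theta+l\omega)$ preserves $\mathcal S_\pm$. Hence \eqref{eq:red2} and the transpose of \eqref{eq:red} show that $G^\up_\theta$ is a Green's function in the sense of Lemma~\ref{lem:wronskian}.

\emph{The contradiction.} Suppose that $S_\theta$ is an integrable family of solutions. By the Borel--Cantelli lemma, $\tr S_\theta(j,j)=O(j^2)$ for a.e.\ $\theta$. So the columns of $S_\theta$ are tempered solutions. By Lemma~\ref{lem:wronskian} they lie in the column space of $R_\theta$. Thus $S_\theta$ has rank exactly two, and
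\[
S_\theta=u\otimes u+v\otimes v
\]
with real, linearly independent tempered solutions $u,v$. The pair $(u,v)$ is unique up to $\mathrm O(2)$, so $|\langle v,Ju\rangle|$ is a well defined measurable function of $\theta$. It is positive by Lemma~\ref{lem:wronskian}. It is invariant under $\theta\mapsto\theta+\omega$, because the Wronskian does not depend on the cut. It is therefore a.e.\ equal to a constant $c>0$. The formula of Lemma~\ref{lem:wronskian} now gives
\[
\|R_\theta(j,k)\|\le c^{-1}\big(\tr S_\theta(j,j)+\tr S_\theta(k,k)\big).
\]
The right-hand side is integrable, contrary to \eqref{eq:notL1}.
\end{proof}

\section{Spectral decomposition: proof of the main theorems}\label{sec:proof}

Let $E_0$, $I$, $V$ and $\mathcal G$ be as in Proposition~\ref{prop:local}. For $E\in\mathcal G$ write $Q=H_V-E$. We determine the spectral type on $\mathcal G$ in three cases.

\medskip
{\bf Case 1.} $E_0\in S_\pp$.

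Here $Q$ reduces to $\pm b_y$ on $\Omega^0_{h/2}$, so $\Gamma,\Psi,Y$ have exponentially decaying matrices. Let $\theta\in\T$, and let $u$ be a polynomially bounded solution of $Q_\theta u=0$. By \eqref{eq:red2}, $u=\Psi_\theta Y^\#_\theta u$ and $b_y(\theta+j\omega)(Y^\#_\theta u)_j=0$ for all $j$. So $Y^\#_\theta u$ has finite support, and $u$ decays exponentially. By Shnol's theorem, $H_{V,\theta}$ is pure point on $\mathcal G$, with exponentially decaying eigenfunctions.

\medskip
{\bf Case 2.} $E_0\in S_\ac$.

Apply $\cF^{-1}$ to the reduction of $\hat Q$. This gives $\Gamma Q+\Psi Y^T=1$ and $\Psi^TQ=\pm a_yY^T$, where $|y|<2$ and $\Gamma_\theta,\Psi_\theta,Y_\theta$ and their transposes are bounded on $\ell^2$ and $\ell^\infty$. Since $\int_\T(\varepsilon^2+(2\cos2\pi k-y)^2)^{-1}dk\le C/\varepsilon$, the Fourier transform and the Cauchy--Schwarz inequality give
\[
\|f\|_\infty^2\le C\big(\varepsilon\|f\|_2^2+\varepsilon^{-1}\|a_yf\|_2^2\big),\qquad 0<\varepsilon<1 .
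\]
Let $\phi$ be the projection of a standard basis vector onto the spectral subspace of $H_{V,\theta}$ for $[E-\varepsilon,E+\varepsilon]$. Then $\|Q_\theta\phi\|_2\le\varepsilon\|\phi\|_2$. Taking $f=Y^T_\theta\phi$, we get $\|\phi\|_\infty^2\le C\varepsilon\|\phi\|_2^2$. Also $\|\phi\|_2^2\le\|\phi\|_\infty$. Hence $\|\phi\|_2^2\le C\varepsilon$. The spectral measures thus have finite upper derivative at each point of $\mathcal G$, and their singular parts give $\mathcal G$ no weight.

\medskip
{\bf Case 3.} $E_0\in S_\scc$.

Let $K$ be any Borel subset of $\mathcal G\cap\Sigma_V$ on which $\Xi(H_V-E)\neq0$. Proposition~\ref{prop:key} applies at every $E\in K$. We show that $K$ has the three properties in Theorem~\ref{thm:general}(c), provided $\ell$ and the ball around $V^0$ are small.

\emph{The exponent $L_2$ vanishes.} At $(E_0,V^0)$ we have $L_1(\xi)=L^{(2)}(0)+|\xi|$ and $L_2(\xi)=0$ for $|\xi|\le3h$, by Lemma~\ref{lem:chains}. By continuity, for $(E,V)$ nearby we have $L_1(0)>0$, $L_1(2h)>L_2(2h)$ and $L_1(3h)-L_1(2h)<2h$. Then $\kappa^1(2h)$ is an integer less than $2$, and convexity gives $L_1(2h)\le L_1(0)+2h$. Suppose that $E\in K$ and $L_2(0)>0$. Then $\kappa^2(0)\ge1$ by Lemma~\ref{lem:AJS}, and so
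\[
L_1(2h)+L_2(2h)\ge L_1(0)+L_2(0)+2h>L_1(2h).
\]
Thus no exponent vanishes on $\T_{2h}$. By the Oseledets theorem, there is then no nonzero bounded solution for a.e.\ $\theta\in\T_{2h}$. This contradicts Proposition~\ref{prop:key}(a).

\emph{The set $K$ is null.} Suppose that $|K|>0$. We have shown that $L_1>0=L_2$ on $K$. By Lemma~\ref{lem:KS} and Fubini's theorem, there is $E\in K$ at which $\mu_V$ has a finite derivative and
\[
S_\theta=\mathrm{Im}\,(H_{V,\theta}-E-i0)^{-1}
\]
exists entrywise and has rank two for a.e.\ $\theta$. This family is real, positive semidefinite and covariant, and $Q_\theta S_\theta=0$. By Fatou's lemma, $\int\tr S_\theta(0,0)\,d\theta\le\pi\mu_V'(E)<\infty$. This contradicts Proposition~\ref{prop:key}(b).

\emph{There are no eigenvalues.} Suppose that $E\in K$ is an eigenvalue of $H_{V,\rho}$, with $\rho$ non-resonant. By \eqref{eq:aubry}, a Bloch wave $u$ solves $\hat Q_\theta u=0$. As $\hat Q$ is real, so does $\bar u$. Put $S_\theta=\mathrm{Re}(u\otimes\bar u)$. This family is covariant and positive semidefinite, and $\tr S_\theta(0,0)=|\psi(\theta)|^2$ is integrable. It has rank two by Lemma~\ref{lem:indep}. This contradicts Proposition~\ref{prop:key}(b) for $\hat Q$.

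\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $m$ be the measure $(\varrho_1+\varrho_2)\,dE\le\mu_0$, and let $\epsilon'$ be small. For a.e.\ $E_0\in S_\bullet$ and all small $\ell$, Proposition~\ref{prop:local} and the three cases above apply, and $m(I\setminus S_\bullet)\le\epsilon'\ell$. By Vitali's covering theorem, finitely many disjoint intervals $I_i$ of this kind, with centers $E_i$, cover $S_\ac\cup S_\pp\cup S_\scc$ up to $m$-measure $\epsilon'$. Their total length is bounded independently of $\epsilon'$. Hence, for $V$ in a small ball $\mathcal U$, the corresponding sets $\mathcal G_i$ satisfy
\[
\sum_{E_i\in S_\bullet}\mu_V(\mathcal G_i)\ge m_\bullet-C\epsilon'\ge m_\bullet-\epsilon .
\]
Let $K_\ac$ and $K_\pp$ be the unions of the sets $\mathcal G_i\cap\Sigma_V$ of the respective types. Cases 1 and 2 give (a) and (b).

For each $E_i\in S_\scc$, Lemma~\ref{lem:golden} provides a scalar coefficient $k_i(E,V)$ of $\Xi(H_V-E)$ such that $k_i(E_i,V^0)=0$ and the linear functional $w\mapsto\partial_gk_i(E_i,V^0+gW_w)|_{g=0}$ is nonzero. We may assume that $k_i$ is analytic on a neighborhood of $I_i\times\mathcal U$. Choose $w\neq0$ outside the kernels of these finitely many functionals. In the Harper case, $w=1$ will do. After shrinking $\mathcal U$, each $k_i(E_i,\cdot)$ is injective on every segment in $\mathcal U$ parallel to $W_w$. The set
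\[
\mathcal E=\{V\in\mathcal U:\ k_i(E_i,V)=0\text{ for some }i\}
\]
then has the stated properties. For $V\notin\mathcal E$, the analytic function $k_i(\cdot,V)$ has finitely many zeros in $I_i$, and these carry no $\mu_V$-mass. Remove them from $\mathcal G_i\cap\Sigma_V$, and let $K_\scc$ be the union of the remaining sets. Case 3 gives (c).

It remains to prove \eqref{eq:masses}. In the Harper case $L^{(1)}=0$ on $\Sigma^{(1)}$, while $L^{(2)}=\log\lambda_2$ and $\kappa^{(2)}=1$ on $\Sigma^{(2)}$ \cite{BJ,Global}. By \cite{DS} and duality, $\varrho_i>0$ a.e.\ on $\Sigma^{(i)}$. By \cite{AD}, $\mu_0$ is absolutely continuous. This gives both equalities in \eqref{eq:masses}.

For positivity, it suffices to show that $0$ is a density point of both spectra. This is clear for the free chain. Otherwise, the IDS of the chain equals $1/2$ at $0$ by symmetry, and it is H\"older continuous \cite{AJ}. On the gap with label $k$ it equals $k\omega$ modulo $1$. As $\omega\in\mathrm{DC}$, this gap lies at distance at least $c|k|^{-C}$ from $0$. Its length is at most $Ce^{-c|k|}$ by \cite{LYZZ}. So the gaps which meet $[-\ell,\ell]$ have total length $o(\ell)$.
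\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each pair $0\le\lambda_1<1<\lambda_2$, apply Theorem~\ref{thm:general} with $\epsilon=m_\scc/2$. Let $\mathcal O$ be the union of the open sets $\mathcal U\setminus\mathcal E$. It contains the potentials \eqref{eq:harper}. For $V\in\mathcal O$, the Lebesgue null set $K_\scc$ has positive $\mu_V$-measure. The set of $\theta$ with $\chi_{K_\scc}(H_{V,\theta})\ne0$ is invariant and has positive measure, so it has full measure. For non-resonant $\theta$ in this set, the range of this projection is a nonzero singular continuous subspace.
\end{proof}

\section{The modulus of continuity: proof of Lemma~\ref{lem:modulus}}\label{sec:modulus}

All constants below are uniform for $V$ and $E\in\R$ in bounded sets. Let $M_n$ be the $n$-step transfer matrix. For $0\le j\le4$ put
\[
\Lambda_n^j(\xi)=\frac1n\sup_{\theta\in\T_\xi}\log\|\wedge^jM_n(\theta)\| .
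\]
Both $\Lambda_n^j$ and $L^j$ are convex in $\xi$ and uniformly bounded, hence uniformly Lipschitz near $\xi=0$. We omit $\xi$ when it is zero. We have $L^j\le\Lambda^j_{2n}\le\Lambda_n^j$. Set
\[
D_j=\Lambda_n^j-L^j,\qquad e_n=D_1+D_2+D_3,\qquad \Delta=e_n-e_{2n}+n^{-1/(A+2)} .
\]
Note that $D_0=D_4=0$ and $\Lambda_n^j-\Lambda_{2n}^j\le\Delta$. We claim that $e_n\le150\Delta$ for large $n$.

\subsection*{A circle without large deviations}
Let $r=n^{-1/(A+1)}$, $N\in\{n,2n\}$ and $1\le j\le3$. Since $\omega\in\mathrm{DC}$, every orbit segment of length $Cr^{-A}=Cnr$ is $r$-dense in $\T$. One step of the rotation changes $\log\|\wedge^jM_N\|$ by at most $C$. Starting from a maximum, we thus find an $r$-dense set of $O(1/r)$ points $\theta_i\in\T$ with
\[
\log\|\wedge^jM_N(\theta_i)\|\ge N\Lambda_N^j-CNr .
\]
Choose an entry $f$ of $\wedge^jM_N$ which obeys the same bound at $\theta_i$. On the disk $|\theta-\theta_i|\le30r$ we have $\log|f|\le N\Lambda_N^j+CNr$. By Cartan's estimate \cite[Chapter I, Theorem 11]{Levin},
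\[
\log|f|\ge N\Lambda_N^j-CNr\log n
\]
on $|\theta-\theta_i|\le3r$, outside disks whose radii sum to at most $cr^2$. Here $c>0$ is as small as we please. The radii of all these disks, for all $i,j,N$, then sum to less than $r/2$. So some circle $\T_\xi$ with $|\xi|\le2\pi r$ misses them all. For large $n$ we obtain
\begin{equation}\label{eq:circle}
\Big|\frac1N\log\|\wedge^jM_N(\theta)\|-\Lambda_N^j\Big|\le\Delta\qquad\text{for all }\theta\in\T_\xi,\quad N\in\{n,2n\},\quad 0\le j\le4 .
\end{equation}

\subsection*{The avalanche argument}
Suppose that $2\Lambda_n^j-\Lambda_n^{j-1}-\Lambda_n^{j+1}\ge20\Delta$. Fix $\theta\in\T_\xi$, and let $B_k$ be the matrix $\wedge^jM_n(\theta+kn\omega)$ divided by its norm. By \eqref{eq:circle}, its second singular value is at most $e^{-16n\Delta}$, and
\[
\|B_{k+1}B_k\|\ge\beta:=e^{-6n\Delta} .
\]
For large $n$, $B_k$ thus lies within $\beta^2/100$ of its leading singular part $u_kv_k^*$, and $|v_{k+1}^*u_k|\ge0.9\beta$. Let $x$ be a unit vector with $|v_k^*x|\ge\beta/2$. Then $\|B_kx\|\ge\beta/2$, and the direction $x'$ of $B_kx$ makes an angle of at most $\beta/50$ with the complex line through $u_k$. Hence $|v_{k+1}^*x'|\ge\beta/2$. By induction, $\|B_{k-1}\cdots B_0\|\ge(\beta/2)^k$ for all $k$. This gives $L^j(\xi)\ge\Lambda_n^j-8\Delta$, and therefore $D_j\le9\Delta$.

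Since $L^j$ is concave in $j$, we have shown for each $1\le j\le3$ that
\[
D_j\le9\Delta\qquad\text{or}\qquad 2D_j-D_{j-1}-D_{j+1}<20\Delta .
\]
The second alternative fails at an interior maximum of $D_j-10\Delta\,j(4-j)$, $0\le j\le 4$. So this maximum is at most $9\Delta$. Hence $D_j\le49\Delta$ for all $j$, which proves the claim.

\subsection*{Conclusion}
The claim says that $e_{2n}\le\frac{149}{150}e_n+n^{-1/(A+2)}$. Therefore $e_n\le Cn^{-c_0}$ along powers of two, for some $c_0=c_0(A)\in(0,1)$. Given a small $\varepsilon>0$, choose such an $n$ comparable to $\log(1/\varepsilon)$, and small enough that replacing $E$ by $E+i\varepsilon$ changes $\wedge^2M_n$ by at most $1$ in norm. As $\|\wedge^2M_n\|\ge1$, we get
\[
L^2(E+i\varepsilon)\le\Lambda^2_n(E)+n^{-1}\le L^2(E)+C(\log1/\varepsilon)^{-c_0}.
\]
On the other hand, the Thouless formula of Lemma~\ref{lem:KS} gives
\[
L^2(E+i\varepsilon)-L^2(E)=\frac12\int\log\Big(1+\frac{\varepsilon^2}{(E-E')^2}\Big)d\mu_V(E')\ge\log(1/\varepsilon)\,\mu_V([E-\varepsilon^2,E+\varepsilon^2]).
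\]
Combining the two estimates proves the lemma. \qed

\end{document}
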